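\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathcal A}
\def\G{\mathcal G}
\def\Dt{\partial_t}

\begin{document}
\title[Lipschitz inertial forms]{Lipschitz inertial forms for the 2D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dynamics of the 2D Navier--Stokes system on its global attractor is governed by a finite autonomous system of ODEs with a globally Lipschitz right-hand side. The unknowns are finitely many Fourier modes and finitely many auxiliary variables, and the velocity is a Lipschitz function of them. The result holds for no-slip and periodic boundary conditions, every viscosity and every square integrable steady force. No spectral gap condition is used, and the construction also applies to parabolic equations which are known to have no inertial manifold.
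\end{abstract}
\maketitle

\section{Introduction}\label{s1}

A basic expectation in the theory of dissipative PDEs is that, once transients have died out, the solutions are described by finitely many parameters which obey a system of ODEs. Such a system is called an inertial form (IF). The main test case is the Navier--Stokes system
\begin{equation}\label{NS}
\Dt u+\nu Au+B(u,u)=f
\end{equation}
in a smooth bounded planar domain with no-slip boundary conditions, or on a two-dimensional torus with zero mean. Here $H$ is the usual $L^2$ space of solenoidal fields, $A$ is the Stokes operator, $B$ is the projected convective term, $\nu>0$ and $f\in H$. This system has a compact global attractor $\A$ of finite fractal dimension, see \cite{CF}.

The standard way to obtain an IF is to project $\A$ one-to-one onto a generic finite-dimensional plane \cite{Ma}. The inverse of the projection is H\"older continuous \cite{FO,HK}, and so is the resulting vector field. Its solutions need not be unique, so this IF does not define a dynamical system, see \cite{EFNT}. Finding a well-posed IF is a long-standing problem, discussed at length in \cite{Rob,Z}. Criteria for the existence of a Lipschitz IF with a Lipschitz change of variables are given in \cite{Rom}, and an IF with uniqueness is constructed in \cite{PRS} when the set $\A-\A$ has finite Assouad dimension. These hypotheses have not been verified for \eqref{NS}, and they can fail for abstract parabolic equations \cite{EKZ}. We also mention the topological reduction in discrete time \cite{RS} and the determining forms of \cite{FJKT}. The latter are Lipschitz ODEs, but in an infinite-dimensional space of trajectories.

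A Lipschitz IF is available whenever the equation has an inertial manifold (IM), see \cite{FST}. However, the spectral gap condition used to construct an IM fails for \eqref{NS}. Kwak \cite{Kw} proposed to overcome this by adding new unknowns, and claimed a Lipschitz IF on the torus. His proof contains an error. Kostianko and Zelik \cite{KZ} found the sharp gap conditions for the enlarged system and showed that they are essentially as restrictive as the original ones. There has been recent progress for scalar equations in one space dimension \cite{Ku}, but the IM problem for the Navier--Stokes system is still listed as open, see e.g.\ \cite{VN}. Moreover, there are parabolic equations with two trajectories on the attractor which approach each other faster than any exponential \cite{EKZ,KZ18}. This is usually interpreted as saying that their dynamics is infinite-dimensional.

The aim of this paper is to show that a Lipschitz IF nevertheless exists. Our main result is the following.

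\begin{theorem}\label{Th1}
For every $\nu>0$ and $f\in H$ there exist $N\in\mathbb N$, a continuous map $\Theta:\A\to\R^N$ and globally Lipschitz maps
$$F:\R^N\to\R^N,\qquad M:\R^N\to D(A^{1/2})$$
such that $M(\Theta(u))=u$ for all $u\in\A$ and, for every solution $u(t)$ of \eqref{NS} lying on $\A$, the function $\zeta(t)=\Theta(u(t))$ solves
\begin{equation}\label{IF}
\frac{d\zeta}{dt}=F(\zeta),\qquad t\in\R .
\end{equation}
Thus $\Theta$ is a homeomorphism of $\A$ onto a compact invariant set of \eqref{IF}, its inverse is Lipschitz, and it conjugates the two flows without a change of time.
\end{theorem}

The first components of $\Theta(u)$ are Fourier coefficients of $u$. So \eqref{IF} is an exact closure of the Galerkin equations by finitely many extra unknowns. Little of the structure of \eqref{NS} is used in the proof.

\begin{theorem}\label{Th2}
The conclusion of Theorem \ref{Th1} holds for every parabolic flow in the sense of Definition \ref{Def}. In particular, it holds on the global attractors of 1D reaction-diffusion-advection systems, including the system without an IM constructed in \cite{KZ18}.
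\end{theorem}

There is no conflict with the counterexamples, because $\Theta$ is only continuous. In the generality of Theorem \ref{Th2} it cannot be made H\"older, see Remark \ref{Rsharp}. We stress that we do not construct an IM: both theorems concern the dynamics on the attractor.

The extra unknowns are built as follows. Whenever a trajectory crosses a fixed section, it emits a vector which we call a label. The unknowns are sums of the past or future labels with exponential weights. They solve linear ODEs driven by the current label, so the task is to recover the current label from these sums in a Lipschitz way. This is possible if the differences of the labels emitted by two trajectories have only boundedly many different sizes. We construct labels with this property which distinguish trajectories at a given scale, and then add up all scales.

Several tools are borrowed from elsewhere. Summing over scales while reusing coordinates is the idea of Assouad's embedding theorem \cite{As}. Coding a flow by cross sections is classical, see \cite{BW}. Periodic and non-periodic points are treated separately in Krieger's embedding theorem \cite{Kr}, and boundaries which every orbit meets only boundedly many times appear in \cite{Li}. We also use balls with random radii, as in \cite{CKR}, Shannon's random coding argument, and the maximal term method of Wiman and Valiron, see \cite{Ha}.

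In Section \ref{s2} we introduce the class of flows, give examples and define a metric in which the flow is Lipschitz in both time directions. Section \ref{s3} contains the key estimates for the weighted sums. The labels are constructed in Section \ref{s4}, and Theorems \ref{Th1} and \ref{Th2} are proved in Section \ref{s5}.

\section{Examples of parabolic flows and an adapted metric}\label{s2}

Let $A$ be a positive self-adjoint operator with compact inverse in a Hilbert space $H$. We denote by $\lambda_n$ its eigenvalues and by $P_n$ the orthoprojector onto the first $n$ eigenvectors, and we put $\|u\|_s=\|A^{s/2}u\|$. The spaces $\R^m$ carry the maximum norm $|\cdot|$.

Given a flow $S(t)$, we write $x_t=S(t)x$. For a function $h$ on the phase space and a pair of points $x,y$ we set
$$\dot h(x)=\frac d{dt}h(x_t)\Big|_{t=0},\qquad [h]=h(x)-h(y).$$

\begin{Def}\label{Def}
A continuous flow $S(t)$, $t\in\R$, on a compact set $\A\subset H$ is \emph{parabolic} if the following two conditions hold.

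1) The trajectories belong to $C^1(\R,H)$ and
\begin{equation}\label{smooth}
\|x_t-y_t\|_1+\|\Dt(x_t-y_t)\|\le C\|x-y\|,\qquad x,y\in\A,\quad 1\le t\le2 .
\end{equation}

2) For every equilibrium $e\in\A$ there is a compact linear operator $\Lambda$ in $H$ such that
\begin{equation}\label{lin}
\|x_1-y_1-\Lambda(x-y)\|=o(\|x-y\|)\quad\text{as } x,y\to e \text{ in }\A .
\end{equation}
\end{Def}

\begin{example}\label{ExNS}
Consider \eqref{NS}. The trajectories on $\A$ extend to uniformly bounded $D(A)$-valued analytic functions in a fixed strip around the real axis, see \cite{CF}. Hence the semigroup is a flow on $\A$, and $x_t$ and $\Dt x_t$ are uniformly bounded in $D(A)$. The difference $U(t)=x_t-y_t$ solves
\begin{equation}\label{dif}
\Dt U+\nu AU+\mathcal B(t)U=0,\qquad \|\mathcal B(t)U\|+\|\mathcal B'(t)U\|\le C\|U\|_1,
\end{equation}
where $\mathcal B(t)U=B(x_t,U)+B(U,y_t)$. We multiply the equation by $U$ and by $tAU$, and its time derivative by $t^2\Dt U$. This gives successively, for $t\le 2$,
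$$\int_0^2\|U\|_1^2\,dt+t\|U(t)\|_1^2+\int_0^2t\|\Dt U\|^2dt+t^2\|\Dt U(t)\|^2\le C\|U(0)\|^2,$$
which proves \eqref{smooth}. If $x,y\to e$, then by interpolation $x_t,y_t\to e$ in $D(A^{1/2})$ uniformly on $[0,1]$. So $\mathcal B(t)$ converges to the linearization at $e$, as an operator from $D(A^{1/2})$ to its dual. The energy estimate then gives \eqref{lin}, where $\Lambda$ is the time-one map of the linearized equation. Thus the flow is parabolic.
\end{example}

\begin{example}\label{ExRDA}
Consider a system $\Dt u+(1-\partial_x^2)u=f(u,\partial_xu)$ with smooth $f$ and periodic boundary conditions, whose global attractor is bounded in $C^k$ for every $k$. Differences of solutions satisfy \eqref{dif} in $H=L^2$, with a first order differential operator $\mathcal B(t)$. Backward uniqueness for such equations is classical, and the argument of Example \ref{ExNS} shows that the flow on the attractor is parabolic.
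\end{example}

From now on we fix a parabolic flow and define
\begin{gather*}
\varrho(x,y)=\int_{-\infty}^0e^{t}\|x_t-y_t\|\,dt,\qquad v(x)=\int_{-\infty}^0e^{t/24}\|\Dt x_t\|\,dt,\\
d(x,y)=\varrho(x,y)+|v(x)-v(y)| .
\end{gather*}
The function $v$ measures the speed, with a long memory. It vanishes exactly at the equilibria. Integrating \eqref{smooth} over initial times in $[-2,-1]$, we get
\begin{equation}\label{now}
\|x-y\|_1+\|\dot x-\dot y\|\le C\varrho(x,y).
\end{equation}
It follows that $v$ and $d$ are continuous, and that $d$ is a metric generating the original topology of $\A$. \emph{All distances, balls and Lipschitz constants on $\A$ below refer to $d$.} A $\rho$-net of a set is a maximal $\rho$-separated subset.

\begin{prop}\label{Pmetric}
There are integers $D,L,n\ge1$ with the following properties.

1) For $\rho\le1/2$, every $\rho$-separated subset of $\A$ has at most $\rho^{-D}$ points.

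2) For all $t\in\R$ and $|s|\le1$,
$$d(x_t,y_t)\le e^{L|t|}d(x,y),\quad v(x_t)\le e^{L|t|}v(x),\quad d(x,x_s)\le L|s|v(x).$$

3) The map $\xi(x)=(P_nx,v(x))\in\R^{n+1}$ and its derivative $\dot\xi$ are $L$-Lipschitz, and $L^{-1}v\le|\dot\xi|\le Lv$.
\end{prop}

\begin{proof}
By \eqref{smooth}, $S(1)$ maps a subset of $\A$ of $H$-diameter $\rho$ into a bounded number of sets of $H$-diameter $\rho/2$. So $\A$ has finite fractal dimension in $H$. Iterating \eqref{smooth}, we also get
$$\varrho(x,y)\le Ce^{-T}+Ce^{CT}\|x_{-T}-y_{-T}\|,\qquad T\ge1.$$
Hence $\A$ has finite fractal dimension with respect to $\varrho$. Adding the bounded scalar $v$ increases it by at most one, which proves 1).

Next, we have
$$\frac d{dt}\varrho(x_t,y_t)=-\varrho(x_t,y_t)+\|x_t-y_t\|,\qquad \dot v=-\frac v{24}+\|\dot x\|.$$
Together with \eqref{now}, this shows that $\dot v$ is Lipschitz and gives the first estimate in 2). By Fubini's theorem, $\varrho(x,x_s)\le|\int_0^sv(x_t)\,dt|$. Taking $y=x_s$ in \eqref{now} and letting $s\to0$, we find $\|\dot x\|_1\le Cv$. So $|\dot v|\le Cv$, and the rest of 2) follows. Finally,
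$$\frac v{24}\le|\dot v|+\|P_n\dot x\|+C\lambda_{n+1}^{-1/2}v .$$
For large $n$ this gives the lower bound in 3). The other claims in 3) follow from the estimates already obtained.
\end{proof}

Near equilibria, $d$ is controlled by the present states and by $v$. This is the reason for the slow weight in the definition of $v$.

\begin{lemma}\label{Leq}
If $v(x)\le d(x,y)^{1/2}$, then $d(x,y)\le C(\|x-y\|+|[v]|)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such pairs along which the quotient $d/(\|x-y\|+|[v]|)$ tends to infinity, where $d=d(x,y)$. Then $\|x-y\|\to0$, so $d\to0$. We may assume that $x,y\to e$, and $e$ is an equilibrium since $v(e)=0$.

Put $T=\lceil6\log(1/d)\rceil$. Since $v(x),v(y)\le2d^{1/2}$, both trajectories have $H$-length at most $2e^{T/24}d^{1/2}\le Cd^{1/4}$ on $[-T,0]$. So they converge to $e$ uniformly on this interval.

As $\Lambda$ is compact, there is $\mu\in(\frac13,\frac23)$ such that $e^\mu\Lambda$ has no spectrum on the unit circle. By \eqref{lin}, the vectors $W_j=e^{\mu j}(x_j-y_j)$ satisfy
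$$W_{j+1}=e^\mu\Lambda W_j+o(\|W_j\|),\qquad -T\le j<0,$$
uniformly in $j$. We solve for the stable component forward from $-T$, and for the unstable component backward from $0$. This gives
$$\max_j\|W_j\|\le C(\|W_0\|+\|W_{-T}\|)+o(1)\max_j\|W_j\| .$$
Here $\|W_{-T}\|\le Cd^2$. Using \eqref{smooth} for $t\ge1-T$ and the boundedness of $\A$ for $t<1-T$, we obtain
$$\|x_t-y_t\|\le Ce^{\mu|t|}(\|x-y\|+d^2),\qquad t\le0.$$
Hence $d\le C(\|x-y\|+d^2)+|[v]|$, a contradiction.
\end{proof}

\section{Key estimates for the weighted sums}\label{s3}

We first construct finitely many sections which serve all non-stationary trajectories, however close they come to the equilibria.

\begin{lemma}\label{Lsec}
There are $\tau\in(0,1)$, constants $c,C>0$ and finitely many triples $\Sigma^-\subset\Sigma\subset\Sigma^+\subset\A$, called sections, each with a positive weight $w$ on $\Sigma^+$ satisfying $C^{-1}v\le w\le Cv$, such that:

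1) Two times at which a trajectory meets the same $\Sigma^+$ differ by at least $\tau$. Every non-stationary trajectory meets one of the sets $\Sigma^-$ in every closed time interval of length one.

2) If $z\in\Sigma$ and $d(z,z')\le cw(z)$, then there is $s$ with $|s|\le\tau/3$ such that
$$z'_s\in\Sigma^+,\qquad w(z_s')=w(z),\qquad w(z)|s|+d(z,z'_s)\le Cd(z,z').$$

3) If $z\in\Sigma^-$, $z'\in\Sigma^+$ and $d(z,z')\le cw(z)$, then $z'\in\Sigma$ and $w(z')=w(z)$.

4) For all $y\in\A$ and $|s|\le\tau$, we have $|s|v(y)\le4L|\xi(y_s)-\xi(y)|$.
\end{lemma}

\begin{proof}
Let $\xi_a$ run over the components of $\xi$ and of $-\xi$. For $w=2^{-i}$, $i\in\Z$, and $k=1,\dots,6$, put
$$U_k(a,w)=\{x\in\A:\ \dot\xi_a(x)\ge w/(kL),\ \ v(x)\le2kw\}.$$
On these sets $w/(6L^2)\le v\le12w$. By Proposition \ref{Pmetric}, there are $c,\tau_1\in(0,1)$ such that, for $k\le5$, the set $U_{k+1}$ contains the $cw$-neighbourhood of $U_k$ and the sets $S(t)U_k$, $|t|\le\tau_1$. Let $\epsilon=\tau_1/(2L)$ and $\tau=\epsilon/(12L)$, and fix $q$ with $2^q>72L^2$.

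A section is specified by $a$ and a residue class modulo $q$. We put
$$\Sigma_k=\bigcup_{w}\{x\in U_k(a,w):\ \xi_a(x)\in\epsilon w\Z\},$$
where $w=2^{-i}$ and $i$ runs over this class. The corresponding sets $U_6(a,w)$ are disjoint, so $w$ is a function on $\Sigma_k$. Take $\Sigma^-=\Sigma_2$, $\Sigma=\Sigma_3$ and $\Sigma^+=\Sigma_5$. Then 3) is immediate.

A trajectory starting on $\Sigma^+$ stays in $U_6(a,w)$ for time $\tau_1$. There $0<\dot\xi_a\le12Lw$, so it needs time at least $\tau$ to reach the next level of $\xi_a$. If $v(y)>0$, choose $w\le v(y)<2w$. Then $y\in U_1(a,w)$ for some $a$, so $y_s\in U_2(a,w)$ and $\dot\xi_a(y_s)\ge w/(2L)$ for $|s|\le\tau_1$. This proves 1) and 4).

In 2) we have $z'\in U_4$, so $z_s'\in U_5$ for $|s|\le\tau_1$. Therefore $\xi_a(z'_s)=\xi_a(z)$ for some $|s|\le5L^2d(z,z')/w$, provided that $c$ is small enough. The required bounds follow.
\end{proof}

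For a given section, a \emph{hit} of $x$ is a time $t$ with $x_t\in\Sigma^+$. We use the same word for the point $x_t$. Fix a pair $x,y$ and write $d=d(x,y)$ and $v=v(x)$. A hit $t$ of $x$ and a hit $t'$ of $y$ are \emph{matched} if
$$|t-t'|\le\tau/3,\qquad w(x_t)=w(y_{t'})=:w_t,\qquad w_t|t-t'|\le Ce^Ld(x_t,y_t),$$
with $C$ from Lemma \ref{Lsec}. Every hit has at most one partner, and matching preserves order. By Lemma \ref{Lsec} and Proposition \ref{Pmetric},
\begin{align}
d(x_t,y_{t'})&\le Ce^{L|t|}d&&\text{for matched hits},\label{match}\\
w&\le Ce^{L|t|}d&&\text{at an unmatched hit $t$ of $x$ or $y$ lying in $\Sigma$}.\label{unmatch}
\end{align}

A \emph{label} $h$ consists of one continuous function $\A\to[0,1]^m$ for each section, vanishing on $\Sigma^+\setminus\Sigma$. For matched hits we put
$$\delta_th=h(x_t)-h(y_{t'}).$$

Any two hits of $x$ satisfy $w(x_{s})\le C_1e^{L|s-t|}w(x_t)$. We fix $\sigma\ge3L$ such that
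\begin{equation}\label{sigma}
C_1e^{-(\sigma-L)\tau}<1,\qquad \sum_{j\ge1}e^{-\sigma\tau j}\le\frac14 .
\end{equation}
We also fix a smooth function $\eta:\R\to[0,1]$ with $\eta(t)=0$ for $t\le-\tau$ and $\eta(t)=1$ for $t\ge0$. Given $K\in\mathbb N$, let $\G h$ be the vector formed by the sums
\begin{equation}\label{G}
\G_k^\pm h(x)=\sum_{t:\ x_t\in\Sigma^+}\eta(\pm t)e^{\mp k\sigma t}w(x_t)h(x_t),\qquad k=1,\dots,K,
\end{equation}
for all sections and both signs. Replacing $x$ by $x_s$ only translates the kernel. Hence $\G h$ is smooth along trajectories, and $\G h$ and its first two derivatives along the flow are bounded by $Cv$. We write
$$E(h)=|[\G h]|+d .$$

\begin{lemma}\label{Lcomp}
If $|\kappa(t)|+|\kappa'(t)|\le Ce^{-\sigma|t|}$, then for every label $h$
\begin{equation}\label{comp}
\Big[\sum_{t:\ x_t\in\Sigma^+}\kappa(t)w(x_t)h(x_t)\Big]=\sum_{t\ \mathrm{matched}}\kappa(t)\,w_t\,\delta_th+O(d),
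\end{equation}
uniformly in $h$. In particular, $G=\G h$ is continuous and
\begin{equation}\label{Gdot}
|[\dot G]|\le C\Big(E(h)+v\max_{|t|\le\tau}|\delta_th|\Big),
\end{equation}
where the maximum is taken over the matched hits of all sections.
\end{lemma}

\begin{proof}
Replacing $\kappa(t')$ by $\kappa(t)$ at a matched hit costs at most
$$Ce^{-\sigma|t|}w_t|t-t'|\le Ce^{-(\sigma-L)|t|}d.$$
By \eqref{unmatch}, an unmatched hit contributes at most the same amount. Since hits are $\tau$-separated, summation gives \eqref{comp}. Continuity follows from \eqref{comp}, \eqref{match} and the uniform continuity of $h$. The derivative of each kernel in \eqref{G} is a multiple of this kernel plus a smooth function supported in $[-\tau,\tau]$. Applying \eqref{comp} to this function, we get \eqref{Gdot}.
\end{proof}

It remains to control the last term in \eqref{Gdot}. The next estimate is our main tool for that.

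\begin{prop}\label{Pread}
Let $J,k_0\in\mathbb N$ and $k_1:=k_0+2J+2\le K$. Let $T_0,r>0$ satisfy $e^{-k_0\sigma T_0/2}\le r$. Suppose that, for the matched hits $|t|\le T_0$ of some section, there are vectors $b_t$ with $|\delta_th-b_t|\le2r$ whose norms take at most $J$ different non-zero values. Then, for all these hits,
\begin{equation}\label{read}
v|\delta_th|\le Ce^{k_1\sigma|t|}\big(E(h)+vr\big),
\end{equation}
where $C$ does not depend on $x,y,h,r,T_0$.
\end{prop}

\begin{proof}
We treat $t\ge0$ using $\G^+_k$. The case $t\le0$ is symmetric.

Consider the non-zero vectors $a_t=\eta(t)w_tb_t$, $-\tau<t\le T_0$. If there are none, there is nothing to prove. We divide the hits $t\ge0$ into classes according to the value of $|b_t|$. There is at most one negative hit, and we put it in a class of its own.

For $k_0\le k\le k_1$, let $t(k)$ maximize $e^{-k\sigma t}|a_t|$. Then $t(k)$ is non-increasing in $k$. By the first condition in \eqref{sigma}, $t(k)$ is the earliest element of its class, so it takes at most $J+1$ values. Since there are $2J+3$ indices, we can find $k$ with $t(k-1)=t(k)=t(k+1)=:t_*$. Maximality for the indices $k\pm1$ gives
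$$e^{-k\sigma t}|a_t|\le e^{-\sigma|t-t_*|}\,e^{-k\sigma t_*}|a_{t_*}|\quad\text{for all }t.$$
By the second condition in \eqref{sigma},
$$\max_te^{-k\sigma t}|a_t|\le2\Big|\sum_te^{-k\sigma t}a_t\Big| .$$
Recall that $C^{-1}ve^{-L|t|}\le w_t\le Cve^{L|t|}$. By \eqref{comp}, the last sum differs from $[\G_k^+h]$ by at most
$$C\big(d+vr+ve^{-(k\sigma-L)T_0}\big)\le C(d+vr).$$
Since $k\sigma+L\le k_1\sigma$, this proves \eqref{read}.
\end{proof}

\section{Construction of the labels}\label{s4}

Displacements along the flow are detected by $\xi$, so the labels only have to detect displacements across it. We call a pair $x,y$ \emph{transversal} if
$$0<d\le \frac{v(x)}{2L}\qquad\text{and}\qquad d\le d(x,y_s)\ \text{ for } |s|\le\tau/3 .$$
For such a pair $v/2\le v(y)\le2v$, and matched hits satisfy
\begin{equation}\label{apart}
d(x_t,y_{t'})\ge e^{-L|t|}d(x,y_{t'-t})\ge e^{-L|t|}d .
\end{equation}
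The aim of this section is to prove the following statement. It is essential that $\beta$ does not depend on $\alpha$.

\begin{prop}\label{Pscale}
There is $\beta\ge2$ such that, for every $\alpha\in(0,1)$, one can find $K$, $m$ and $C$ with the following property. For every sufficiently small $r>0$ there is an $r^{-\beta}$-Lipschitz label $h$ with values in $[0,1]^m$ such that, for all transversal pairs,
\begin{align}
v|\delta_th|&\le C(E(h)+vr)&&\text{for all matched hits } |t|\le\tau,\label{reg}\\
vr^\alpha&\le CE(h)&&\text{if } d\ge r.\label{sep}
\end{align}
\end{prop}

Throughout this section $r$ is small and constants do not depend on it. We put
$$\gamma=\frac\alpha2,\quad \ell=\log\frac1r,\quad T=\frac{\gamma\ell}{18\sigma},\quad \beta_0=7D+11,\quad \theta=r^{\beta_0+3}.$$
Then $T+2\le\ell/L$, and $S(t)$ is $r^{-1}$-Lipschitz for $|t|\le\ell/L$. We call $x$ \emph{nearly periodic} if $d(x,x_p)\le\theta$ for some $p\in[\tau,T]$. Such points and the remaining ones need different labels.

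\begin{lemma}\label{Lper}
Let $K\ge9$. There is an $r^{-\beta_0}$-Lipschitz label $h'$, with a number of components independent of $r$, with the following property. If the pair $x,y$ is transversal and both points are nearly periodic, then \eqref{reg} holds for $h'$. If also $d\ge r$, then $vr^\gamma\le CE(h')$.
\end{lemma}

\begin{proof}
The idea is that a nearly periodic trajectory selects one small ball and emits the name of this ball at every visit.

\emph{Step 1. Selecting a ball.} For each section, let $z_1,z_2,\dots$ be an $r^7$-net of $\Sigma^-\cap\{w\ge r^3\}$. It has at most $r^{-7D}$ points. The functions
$$m_i(x)=\min_{|s|\le T}d(x_s,z_i)$$
are $r^{-1}$-Lipschitz. Put $\omega=r^{7D+9}$. For radii $\rho_i\in[r^7,2r^7]$, define
$$\chi_i=\min\Big\{1,\ \frac{(\rho_i-m_i)_+}\omega,\ \min_{j<i}\frac{(m_j-\rho_j)_+}\omega\Big\}.$$
At each point at most one $\chi_i$ is non-zero. Call the radii good for $x$ if $|m_j(x)-\rho_j|\ge\omega$ for all $j$. If they are good and $m_j(x)\le r^7$ for some $j$, then $\chi_i(x)=1$ for the first $i$ with $m_i(x)<\rho_i$.

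Choose the radii independently and uniformly. For fixed $x$, the probability that $|m_j(x)-\rho_j|<2\omega$ for some $j$ is at most $4r^2\le r$. An $\omega r$-net of $\A$ has at most $r^{-D(7D+10)}$ points. By the union bound over this net, there are $D(7D+10)+1$ systems of radii such that, for every $x\in\A$, one of them is good for $x$. We construct a label $h$ for each system, and let $h'$ consist of all these labels.

\emph{Step 2. The label.} The point $z_i$ has at most $C\ell$ hits in $[-T-1,T+1]$. So there is $R_i\in[r^4,2r^4]$ such that none of their distances to $z_i$ lies in $[R_i-r^5,R_i+2r^5]$. Let $\phi_i:\A\to[0,1]$ be $r^{-5}$-Lipschitz, equal to $1$ where $d(\cdot,z_i)\le R_i$ and to $0$ where $d(\cdot,z_i)\ge R_i+r^5$. We claim that
\begin{equation}\label{01}
\phi_i(z)\in\{0,1\}\quad\text{if } z\in\Sigma^+\text{ and }\chi_i(z)>0 .
\end{equation}
Indeed, if $\phi_i(z)>0$, then $z\in\Sigma$ and $w(z)\ge r^3$ by Lemma \ref{Lsec}. Since $m_i(z)<2r^7$, the point $z$ is within $2r^6$ of $S(s)z_i$ for some $|s|\le T$. By Lemma \ref{Lsec} again, $z_i$ has a hit in $[-T-1,T+1]$ within distance $Cr^6$ of $z$. Now \eqref{01} follows from the choice of $R_i$.

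Take vectors $e_i$ in the unit cube of dimension $\lceil14D/\gamma\rceil$ with $|e_i-e_j|\ge r^{\gamma/2}$ for $i\ne j$, and put
$$h=\sum_i\chi_i\phi_i\,(1,e_i).$$
This is a label by Lemma \ref{Lsec}. Its Lipschitz constant is at most $C(r\omega)^{-1}\le r^{-\beta_0}$.

\emph{Step 3. Proof of \eqref{reg}.} Let $d(x,x_p)\le\theta$ with $p\in[\tau,T]$. Then $d(x_s,x_{s+p})\le\theta r^{-2}$ for $|s|\le2\ell/L$. Applying this at most $C\ell$ times, we get $|m_i(x_t)-m_i(x)|\le C\ell\theta r^{-2}$, and therefore
\begin{equation}\label{inv}
|\chi_i(x_t)-\chi_i(x)|\le r,\qquad |t|\le\ell/L+1 .
\end{equation}
Put $a(x)=\sum_i\chi_i(x)(1,e_i)$. By \eqref{01} and \eqref{inv}, at every hit in this interval $h(x_t)$ is within $r$ of either $0$ or $a(x)$. The same holds for $y$. So $\delta_th$ is within $2r$ of one of the vectors $0$, $a(x)$, $-a(y)$, $a(x)-a(y)$. Proposition \ref{Pread} with $J=3$, $k_0=1$ and $T_0=\ell/L$ gives
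\begin{equation}\label{readper}
v|\delta_th'|\le Ce^{9\sigma|t|}(E(h')+vr),\qquad|t|\le\ell/L .
\end{equation}
In particular, \eqref{reg} holds.

\emph{Step 4. Separation.} Let $d\ge r$, so that $v\ge r$. For some section, $x$ has a hit in $[0,1]$ lying in $\Sigma^-\cap\{w\ge r^3\}$. By Step 1, $\chi_i(x)=1$ for some system of radii and some $i$. By Lemma \ref{Lsec}, $x$ has a hit $t$ with $|t|\le T+1$, $x_t\in\Sigma$ and $d(x_t,z_i)\le Cr^7$. By \eqref{inv}, $h(x_t)$ is within $r$ of $(1,e_i)$.

If this hit is unmatched, then \eqref{unmatch} gives $v\le Ce^{2LT}d\le Cr^{-\gamma}d$, and we are done. If it is matched, then $d(x_t,y_{t'})\ge r^2$ by \eqref{apart}, so $\phi_i(y_{t'})=0$. Thus $h(y_{t'})$ is either zero or equal to $\lambda(1,e_j)$ with $j\ne i$ and $0<\lambda\le1$. Since $|(1,e_i)-\lambda(1,e_j)|\ge\frac12|e_i-e_j|$, we get $|\delta_th|\ge\frac13r^{\gamma/2}$. As $e^{9\sigma T}=r^{-\gamma/2}$, estimate \eqref{readper} yields $vr^\gamma\le C(E(h')+vr)$. The last term is absorbed for small $r$.
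\end{proof}

\begin{lemma}\label{Laper}
There is $\beta\ge\beta_0$, depending only on $D$, such that the following holds. For some $K\ge9$ independent of $r$, there is an $r^{-\beta}$-Lipschitz label $h''$, with a number of components independent of $r$, which satisfies \eqref{reg} for all transversal pairs. If, in addition, $d\ge r^{\beta_0+1}$ and at least one of $x,y$ is not nearly periodic, then $vr^\gamma\le CE(h'')$.
\end{lemma}

\begin{proof}
Here each hit emits a fixed number of random bits.

\emph{Step 1. The balls.} For each section, let $Z$ be the set of all $z\in\Sigma^-$ such that $w(z)\ge\theta$ and $d(z,z_p)>\theta r$ for all $p\in[\tau,T]$. Put
$$\rho=\theta r^3,\qquad\omega=\rho^{D+1}r^2,$$
and let $z_1,z_2,\dots$ be a $\rho$-net of $Z$. Denote by $O_i$ the closed ball of radius $3\rho$ around $z_i$. Hits in $O_i$ lie in $\Sigma$ and have weight at least $\theta$. Moreover,
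\begin{equation}\label{once}
\text{a trajectory has at most one hit in $O_i$ during time $T$.}
\end{equation}
Indeed, two such hits would give $d(z_i,S(p)z_i)\le3\rho+3\rho/r<\theta r$ for some $p\in[\tau,T]$.

For radii $\rho_i\in[\rho,2\rho]$, let $\phi_i:\A\to[0,1]$ be $\omega^{-1}$-Lipschitz, equal to $1$ where $d(\cdot,z_i)\le\rho_i$ and to $0$ where $d(\cdot,z_i)\ge\rho_i+\omega$. Call a hit $z$ \emph{exceptional} if $\rho_i<d(z,z_i)<\rho_i+\omega$ for some $i$. For other hits put $I(z)=\{i:\phi_i(z)=1\}$.

Let $\mathcal N$ be an $\omega r^2$-net of $\A$. For $x\in\A$, choose $\hat x\in\mathcal N$ with $d(x,\hat x)\le\omega r^2$. Consider a hit of $x$ in $[-1,T]$ which lies in some $O_i$. By Lemma \ref{Lsec}, there is a hit of $\hat x$ at distance at most $C\omega r<\omega/2$ from it, and their times differ by at most $\tau/3$. We call this hit of $\hat x$ its \emph{copy}.

\emph{Step 2. There are few exceptional hits.} We claim that, for some $J$ depending only on $D$, the radii can be chosen so that no trajectory has $J$ exceptional hits during time $T$.

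Choose the radii independently and uniformly. Suppose that $x$ has $J$ exceptional hits in $[0,T]$. By \eqref{once}, they correspond to $J$ different indices $i$. For each of these indices, $\rho_i$ is within $2\omega$ of the distance from $z_i$ to one of the at most $C\ell$ hits of $\hat x$ in $[-1,T+1]$. For fixed $\hat x$, the probability of this is at most
$$\big(\rho^{-D}\,C\ell\,\omega/\rho\big)^J\le r^J.$$
Since $\#\mathcal N\le(\omega r^2)^{-D}$, which is a fixed power of $r$, the claim follows for large $J$. We fix such radii.

\emph{Step 3. The label.} For bits $\epsilon_{ik}\in\{0,1\}$, $k=1,\dots,m$, define the components of $h''$ by
$$h''_k(x)=\operatorname{dist}\Big(\sum_i\epsilon_{ik}\phi_i(x),\,2\Z\Big).$$
This is a label with Lipschitz constant at most $\rho^{-D}\omega^{-1}=r^{-\beta}$, where
$$\beta=(2D+1)(\beta_0+6)+2 .$$
At a non-exceptional hit $z$, the value $h''_k(z)$ is the parity of $\sum_{i\in I(z)}\epsilon_{ik}$. So $|\delta_th''|\in\{0,1\}$ for all but at most $2J$ matched hits with $|t|\le T/3$. We apply Proposition \ref{Pread} with $2J+1$ values, $T_0=T/3$, $k_0=\lceil108/\gamma\rceil$ and $K=k_0+4J+4$. For any choice of the bits, it gives
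\begin{equation}\label{readaper}
v|\delta_th''|\le Ce^{K\sigma|t|}(E(h'')+vr),\qquad|t|\le T/3 .
\end{equation}
In particular, \eqref{reg} holds.

\emph{Step 4. Reduction to a system of congruences.} Put $T'=\gamma\ell/(K\sigma)\le T/6$. Let $d\ge r^{\beta_0+1}$ and suppose that $x$ is not nearly periodic. The argument for $y$ is the same, because $v(y)$ is comparable to $v$.

All hits of $x$ in $[0,T']$ which lie in $\Sigma^-$ belong to $Z$. Indeed, their weights are at least $cvr\ge\theta$, and $d(x_t,x_{t+p})\ge r\,d(x,x_p)>\theta r$ for $p\in[\tau,T]$. By Lemma \ref{Lsec}, some section has at least $cT'$ such hits. If one of them is unmatched, then $v\le Ce^{2LT'}d\le Cr^{-\gamma}d$, and we are done.

Otherwise we discard the at most $2J$ matched pairs which contain an exceptional hit. We can keep $n_0=\lceil cT'/2\rceil$ pairs $(t_j,t_j')$, listed in increasing order. Let $I_j$ be the symmetric difference of $I(x_{t_j})$ and $I(y_{t_j'})$. If $\delta_{t_j}h''=0$ for all $j$, then
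\begin{equation}\label{cong}
\sum_{i\in I_j}\epsilon_{ik}\equiv0\pmod 2,\qquad j=1,\dots,n_0,\quad k=1,\dots,m.
\end{equation}

Every $I_j$ is non-empty. Indeed, $x_{t_j}$ is within $\rho$ of some $z_i$, while $d(x_{t_j},y_{t'_j})\ge rd>6\rho$ by \eqref{apart}. By \eqref{once}, each index belongs to at most two of the sets $I_j$. Select a set and an index in it, remove the at most two sets containing this index, and repeat. This selects at least $n_0/2$ sets whose indicators are linearly independent modulo $2$. So, for independent uniform bits, \eqref{cong} has probability at most $2^{-mn_0/2}$.

\emph{Step 5. Choice of the bits.} We count the families $(I_j)$ arising from all pairs $x,y$. If $z$ is a non-exceptional hit with copy $\hat z$, then
$$I(z)=\{i:\ d(\hat z,z_i)<\rho_i+\omega/2\}.$$
Copies occur in the same order as the original hits. Hence the sequence $(I(x_{t_j}))_j$ is determined by three things: the point $\hat x$, the set of those $j$ for which $I(x_{t_j})\ne\emptyset$, and a subset of the hits of $\hat x$ in $[-2,T+1]$. The same is true for $y$. So there are at most $e^{C\ell}$ families, with $C$ independent of $m$ and $r$.

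Since $n_0\ge c'\ell$ with $c'>0$ independent of $m$ and $r$, we can fix $m$ such that $e^{C\ell}2^{-mn_0/2}<1$ for all small $r$. Then some choice of the bits violates \eqref{cong} for every family. For this choice $|\delta_{t_j}h''|=1$ for some $j$, and \eqref{readaper} gives $v\le Cr^{-\gamma}(E(h'')+vr)$. Absorbing the last term finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pscale}]
Take $h=(r^\gamma h',h'')$. Then $E(h)\ge r^\gamma E(h')$ and $E(h)\ge E(h'')$. Estimate \eqref{sep} follows from Lemma \ref{Lper} if both points are nearly periodic, and from Lemma \ref{Laper} otherwise.

It remains to check \eqref{reg} for the part $r^\gamma h'$. If both points are nearly periodic, this is Lemma \ref{Lper}. If $d\le r^{\beta_0+1}$, then $|\delta_th'|\le Cr$ by \eqref{match} and the Lipschitz bound. In the remaining case, Lemma \ref{Laper} gives $vr^\gamma|\delta_th'|\le vr^\gamma\le CE(h'')$.
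\end{proof}

\section{Inertial forms without spectral gap conditions}\label{s5}

We now add up the scales. The error made at one scale is absorbed by the separation achieved at the next one, and two blocks of coordinates suffice for all scales.

\begin{theorem}\label{Thkey}
There exist $d_0>0$ and a continuous map $G:\A\to\R^{N_0}$, smooth along trajectories, such that
\begin{align}
|[\dot G]|&\le C(|[G]|+d)&&\text{for all }x,y\in\A,\label{K1}\\
d&\le C(|[G]|+|[\xi]|)&&\text{if } d\le d_0\text{ and }v(x)\ge d^{1/2}.\label{K2}
\end{align}
\end{theorem}

\begin{proof}
Take $\beta$ from Proposition \ref{Pscale} and put $\alpha=1/(16\beta)$. Let $r_{j+1}=r_j^{2\beta}$, where $r_0$ is so small that the proposition applies and $\sum_jr_j^\alpha\le1$. Let $h_j$ be the label corresponding to $r=r_j$. We define
$$h=\Big(\sum_{j\text{ even}}r_j^\alpha h_j,\ \sum_{j\text{ odd}}r_j^\alpha h_j\Big),\qquad G=\G h .$$

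\emph{Step 1. Transversal pairs.} We claim that for such pairs
\begin{equation}\label{tr}
|[\dot G]|+vd^{1/4}\le CE(h).
\end{equation}
The left-hand side is bounded and $E(h)\ge d$, so we may assume that $r_j\le d<r_{j-1}$ with $j$ large. Put $\varepsilon=r_j^{2\alpha}=r_{j-1}^{1/4}$, so that $\varepsilon\ge d^{1/4}$.

Only the scales $j-1$ and $j$ matter. Indeed, using \eqref{match} and the Lipschitz bounds for $i\le j-2$, and $|\delta_th_i|\le1$ for $i\ge j+1$, we get
\begin{equation}\label{other}
\sum_{i\ne j-1,\,j}r_i^\alpha|\delta_th_i|\le Ce^{L|t|}r_{j-2}^{-\beta}r_{j-1}+Cr_{j+1}^\alpha\le Ce^{L|t|}\varepsilon^2 .
\end{equation}
By \eqref{comp}, the other scales therefore contribute at most $C(d+v\varepsilon^2)$ to $[G]$. Since $h_{j-1}$ and $h_j$ lie in different blocks,
\begin{equation}\label{two}
r_{j-1}^\alpha E(h_{j-1})+r_j^\alpha E(h_j)\le C(E(h)+v\varepsilon^2).
\end{equation}
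On the other hand, $v\varepsilon\le Cr_j^\alpha E(h_j)$ by \eqref{sep}. For large $j$ we conclude that $v\varepsilon\le CE(h)$, and that the left-hand side of \eqref{two} is at most $CE(h)$. Now \eqref{reg} for $h_{j-1}$ and $h_j$, together with \eqref{other}, gives
$$v|\delta_th|\le C\big(E(h)+vr_{j-1}+v\varepsilon^2\big)\le CE(h),\qquad|t|\le\tau .$$
In view of \eqref{Gdot}, this proves \eqref{tr}.

\emph{Step 2. General pairs.} Let $c_0>0$ be small. If $d\ge c_0v(x)$, then $v(x)+v(y)\le Cd$, and \eqref{K1} follows from $|\dot G|\le Cv$. For small $d_0$, distinct points with $d\ge c_0v(x)$ do not occur in \eqref{K2}.

Let $d<c_0v(x)$. Choose $s\in[-\tau,\tau]$ which minimizes $d':=d(x,y_s)$. Then $d'\le d$, and part 4) of Lemma \ref{Lsec} gives
\begin{equation}\label{shift}
|s|v(y)\le C(|[\xi]|+d')\le Cd .
\end{equation}
For small $c_0$ this implies $|s|\le\tau/2$. So either $d'=0$ or the pair $x,y_s$ is transversal. Passing from $y_s$ to $y$ changes $G$ and $\dot G$ by at most $C|s|v(y)\le Cd$. Hence \eqref{tr} yields
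$$|[\dot G]|+v(x)(d')^{1/4}\le C(|[G]|+d),$$
which contains \eqref{K1}. By \eqref{shift} we also have
$$d\le d'+L|s|v(y)\le C(d'+|[\xi]|).$$
If $v(x)\ge d^{1/2}$, the last two estimates give $(d')^{3/4}\le C(|[G]|+|[\xi]|+d')$. For small $d_0$ the term $d'$ is absorbed. So $d'\le C(|[G]|+|[\xi]|)$, and \eqref{K2} follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Th1} and \ref{Th2}]
By Examples \ref{ExNS} and \ref{ExRDA}, it suffices to treat a general parabolic flow. Put
$$\Theta(x)=\big(P_{n_1}x,\ v(x),\ G(x)\big),\qquad n_1\ge n .$$
We claim that, if $n_1$ is large enough, then
\begin{equation}\label{final}
d(x,y)\le C|\Theta(x)-\Theta(y)|,\qquad x,y\in\A .
\end{equation}
There are three cases. If $v(x)\le d^{1/2}$, then Lemma \ref{Leq} and \eqref{now} give
$$d\le C\big(\|P_{n_1}(x-y)\|+\lambda_{n_1+1}^{-1/2}d+|[v]|\big),$$
and the middle term is absorbed. If $v(x)\ge d^{1/2}$ and $d\le d_0$, we use \eqref{K2}. If $d\ge d_0$, then $\|x-y\|\ge c>0$ by compactness, so $\|P_{n_1}(x-y)\|\ge c/2$ for large $n_1$. This proves \eqref{final}.

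The map $\Theta$ is continuous, and it is $C^1$ along trajectories. By \eqref{now}, Proposition \ref{Pmetric}, \eqref{K1} and \eqref{final},
$$\|x-y\|_1+|\dot\Theta(x)-\dot\Theta(y)|\le C|\Theta(x)-\Theta(y)| .$$
Therefore the formulas $M(\Theta(x))=x$ and $F(\Theta(x))=\dot\Theta(x)$ define Lipschitz maps on $\Theta(\A)$. By Kirszbraun's theorem, they extend to globally Lipschitz maps on $\R^N$. By construction, $\Theta(x_t)$ solves \eqref{IF} for every $x\in\A$. The theorems are proved.
\end{proof}

We conclude by discussing what can and cannot be improved.

\begin{rem}\label{Rsharp}
In Theorem \ref{Th2}, the map $\Theta$ cannot in general be H\"older continuous with respect to the norm of $H$. Indeed, the attractor constructed in \cite{KZ18} contains two different trajectories with $\|x_t-y_t\|\le Ce^{-at^3}$ for $t\ge0$ and some $a>0$. For any Lipschitz system \eqref{IF}, on the other hand,
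$$|\Theta(x_t)-\Theta(y_t)|\ge e^{-Ct}|\Theta(x)-\Theta(y)| .$$
Thus super-exponential attraction rules out a H\"older change of variables, but it does not rule out a Lipschitz IF. Our coordinates depend on the history of a point, and they keep such trajectories apart by remembering where they came from.
\end{rem}

\begin{rem}
The proof gives no information about solutions of \eqref{IF} outside $\Theta(\A)$. In particular, we do not claim that $M(\R^N)$ is an invariant manifold or that it has the exponential tracking property, and the existence of an IM for \eqref{NS} is not decided here. We have also made no attempt to optimize $N$, and we do not know whether $F$ can be chosen of class $C^1$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{As} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France 111 (1983).
\bibitem{BW} R. Bowen and P. Walters, \emph{Expansive one-parameter flows}, J. Differential Equations 12 (1972).
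\bibitem{CKR} G. C\u alinescu, H. Karloff and Y. Rabani, \emph{Approximation algorithms for the 0-extension problem}, SIAM J. Comput. 34 (2005).
\bibitem{CF} P. Constantin and C. Foias, \emph{Navier--Stokes Equations}, University of Chicago Press, 1988.
\bibitem{EFNT} A. Eden, C. Foias, B. Nicolaenko and R. Temam, \emph{Exponential Attractors for Dissipative Evolution Equations}, Masson and Wiley, 1994.
\bibitem{EKZ} A. Eden, V. Kalantarov and S. Zelik, \emph{Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors}, Russian Math. Surveys 68 (2013).
\bibitem{FJKT} C. Foias, M. Jolly, R. Kravchenko and E. Titi, \emph{A determining form for the two-dimensional Navier--Stokes equations: the Fourier modes case}, J. Math. Phys. 53 (2012).
\bibitem{FO} C. Foias and E. Olson, \emph{Finite fractal dimension and H\"older--Lipschitz parametrization}, Indiana Univ. Math. J. 45 (1996).
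\bibitem{FST} C. Foias, G. Sell and R. Temam, \emph{Inertial manifolds for nonlinear evolutionary equations}, J. Differential Equations 73 (1988).
\bibitem{Ha} W. Hayman, \emph{The local growth of power series: a survey of the Wiman--Valiron method}, Canad. Math. Bull. 17 (1974).
\bibitem{HK} B. Hunt and V. Kaloshin, \emph{Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces}, Nonlinearity 12 (1999).
\bibitem{KZ18} A. Kostianko and S. Zelik, \emph{Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions}, Commun. Pure Appl. Anal. 17 (2018).
\bibitem{KZ} A. Kostianko and S. Zelik, \emph{Kwak transform and inertial manifolds revisited}, arXiv preprint, November 2019.
\bibitem{Kr} W. Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems 2 (1982).
\bibitem{Ku} I. Kukavica, \emph{Inertial manifolds for second-order parabolic equations in one space dimension}, arXiv:2611.39185.
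\bibitem{Kw} M. Kwak, \emph{Finite-dimensional inertial forms for the 2D Navier--Stokes equations}, Indiana Univ. Math. J. 41 (1992).
\bibitem{Li} E. Lindenstrauss, \emph{Lowering topological entropy}, J. Anal. Math. 67 (1995).
\bibitem{Ma} R. Ma\~n\'e, \emph{On the dimension of the compact invariant sets of certain non-linear maps}, Lecture Notes in Math. 898, Springer, 1981.
\bibitem{PRS} E. Pinto de Moura, J. Robinson and J. S\'anchez-Gabites, \emph{Embedding of global attractors and their dynamics}, Proc. Amer. Math. Soc. 139 (2011).
\bibitem{Rob} J. Robinson, \emph{Dimensions, Embeddings, and Attractors}, Cambridge University Press, 2011.
\bibitem{RS} J. Robinson and J. S\'anchez-Gabites, \emph{On finite-dimensional global attractors of homeomorphisms}, Bull. London Math. Soc. 48 (2016).
\bibitem{Rom} A. Romanov, \emph{Finite-dimensional limiting dynamics for dissipative parabolic equations}, Sb. Math. 191 (2000).
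\bibitem{VN} T. N. H. Vu and T. H. Nguyen, \emph{Periodicity and inertial manifolds for Navier--Stokes flows on $d$-spheres}, arXiv:2610.11084.
\bibitem{Z} S. Zelik, \emph{Inertial manifolds and finite-dimensional reduction for dissipative PDEs}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014).
\end{thebibliography}
\end{document}
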